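\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[equation]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\G}[1]{\Gamma\langle #1\rangle}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\diam}{diam}

\title{On the Schoen--Uhlenbeck Theorem for Carnot Groups and Fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether energy minimizing maps into a closed manifold $N$ remain partially regular when the domain is not Riemannian. They do so on all Dirichlet spaces with volume doubling, a Poincar\'e inequality and an upper capacity bound if and only if $N$ is simply connected. Every other $N$ receives a nowhere continuous minimizer from the Carnot group $\bH^1\times\R$. On the Heisenberg groups $\bH^n$, $n\ge2$, and on all Lipschitz $1$-connected Carnot groups, partial regularity holds for every $N$. The positive results rest on a manifold-valued form of Eriksson-Bique's Whitney blending, which replaces the monotonicity formula and the radial extensions of the Euclidean theory.
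\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Schoen and Uhlenbeck \cite{SU} proved that an energy minimizing map from a Riemannian manifold into a closed manifold is smooth outside a small closed set. The Dirichlet energy also makes sense on sub-Riemannian spaces, on limits of manifolds and on fractals, where real-valued harmonic functions are known to be H\"older continuous. Are minimizing maps from such spaces continuous outside a small closed set? We show that the answer depends on the fundamental group of the target.

Throughout, $N$ is a closed connected smooth submanifold of $\R^m$. Let $(X,d)$ be a complete connected metric space, $\mu$ a Radon measure of full support, and $(\cE,\cF)$ a strongly local regular Dirichlet form with energy measures $\G f$. We call this structure \emph{admissible} if there are $\beta\ge2$, $\Lambda\ge 3$ and $C$ such that the following hold for all balls $B=B(x,r)$.
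\begin{enumerate}
\item[(VD)] $\mu(2B)\le C\mu(B)$.
\item[(PI)] $\int_B|f-f_B|^2d\mu\le Cr^\beta\,\G f(\Lambda B)$ for all $f\in\cF$.
\item[(Cap)] Some $\psi\in\cF\cap C(X)$ equals $1$ on $B$, vanishes off $2B$, and has $\cE(\psi)\le C\mu(B)r^{-\beta}$.
\end{enumerate}
Examples are Carnot groups and $\mathrm{RCD}(0,n)$ spaces, with $\beta=2$, and generalized Sierpi\'nski carpets in all dimensions \cite{BB}, with $\beta>2$.

Let $\Omega\subset X$ be open and non-empty. A map $u\in\cF_\loc(\Omega;N)$ is \emph{minimizing} if $\G u(K)\le\G w(K)$ whenever $K\subset\Omega$ is compact and $w\in\cF_\loc(\Omega;N)$ equals $u$ a.e.\ off $K$. It is \emph{partially regular} if it has a locally H\"older representative outside a relatively closed set $\Sigma\subset\Omega$ of zero capacity with
\[
\mathcal H^{-\beta}(\Sigma):=\lim_{\rho\to0}\ \inf\Big\{\sum_i\frac{\mu(B(x_i,r_i))}{r_i^\beta}:\ \Sigma\subset\bigcup_iB(x_i,r_i),\ r_i<\rho\Big\}=0 .
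\]
If $\mu(B(x,r))\simeq r^Q$ with $Q\ge\beta$, this says that $\mathcal H^{Q-\beta}(\Sigma)=0$.

\begin{theorem}\label{thm:A}
The following are equivalent.
\begin{enumerate}
\item $N$ is simply connected.
\item Every minimizing map from an open subset of an admissible space into $N$ is partially regular.
\item Every minimizing map from an open subset of the Carnot group $\bH^1\times\R$, with its standard energy, into $N$ has a representative which is continuous at some point.
\end{enumerate}
\end{theorem}

Thus the Schoen--Uhlenbeck theorem fails completely on a four-dimensional Lie group, already for maps into the circle. The obstruction disappears if loops in the domain bound Lipschitz discs. A metric space $Y$ is \emph{Lipschitz $1$-connected} if there is $C$ such that, for $j=0,1$, every $L$-Lipschitz map $S^j\to Y$ has a $CL$-Lipschitz extension to the unit ball of $\R^{j+1}$.

\begin{theorem}\label{thm:B}
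Let $G$ be a Lipschitz $1$-connected Carnot group with horizontal frame $X_1,\dots,X_l$, and let $\cE(f)=\int_G\sum_{i,j}\mathsf A_{ij}X_if\,X_jf\,dx$, where $\mathsf A$ is symmetric, bounded, measurable and uniformly positive definite. Then for every $N$, every minimizing map from an open subset of $G$ into $N$ is partially regular.
\end{theorem}

The groups $\bH^n$ with $n\ge2$ are Lipschitz $1$-connected \cite{Al,WY}. By Darboux's theorem, Theorem \ref{thm:B} therefore applies to all sub-Riemannian contact manifolds of dimension at least five. For the standard energy, H\"older continuity off $\Sigma$ improves to smoothness by \cite{XZ}. Both positive results come with an $\varepsilon$-regularity statement that needs smallness on one ball only; see Theorem \ref{thm:eps}.

The group $\bH^1$ is not Lipschitz $1$-connected \cite{BF}, and our counterexample needs the additional factor $\R$. So we leave the following case open.

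\begin{question}
Are minimizing maps from $\bH^1$ partially regular when $\pi_1(N)\neq0$?
\end{question}

\subsection{Background on partial regularity}
The proof in \cite{SU} uses the monotonicity formula, which also gives the sharper bound $\dim\Sigma\le n-3$ on $n$-dimensional domains. Hardt and Lin \cite{HL} and Hardt, Kinderlehrer and Lin \cite{HKL} built competitors by an averaged projection onto $N$, which requires $\pi_1(N)=0$. Luckhaus \cite{Lu} treated all targets by homogeneous extension over a cubical grid. Shi \cite{Sh} proved the case $G=\R^n$ of Theorem \ref{thm:B}. See \cite{GJZ} for Alexandrov domains, which have bi-Lipschitz charts off a small set.

Without Euclidean charts, the known results carry further hypotheses. Jost \cite{Jo} assumes that the target is non-positively curved, as do Lin \cite{Lin} and Zhang and Zhu \cite{ZZ}. For H\"ormander vector fields, Jost and Xu \cite{JX} assume that the image lies in a small ball. Haj{\l}asz and Strzelecki \cite{HS} treat spheres when the exponent of the energy equals the homogeneous dimension. The closest work is that of Wang \cite{Wa}. He proves that a weakly harmonic map on a Carnot group is smooth where its rescaled energy is small at all nearby centres and scales; in $\R^n$ this hypothesis is supplied by the monotonicity formula. To our knowledge, partial regularity of minimizers with a general closed target had not been decided on any non-abelian Carnot group. Rivi\`ere's everywhere discontinuous harmonic maps \cite{Ri} have a Euclidean domain and are not minimizing.

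\subsection{Key proof ideas}
For a ball $B$ of radius $r$ put
\[
\Theta_u(B)=\frac{r^\beta}{\mu(B)}\G u(B).
\]
We distinguish two settings. In \emph{Case I}, $X$ is admissible and $N$ is simply connected. In \emph{Case II}, $X=G$ is as in Theorem \ref{thm:B} and $N$ is arbitrary. The positive results follow from one lemma, which does not assume minimality.

\begin{lemma}\label{lem:blend}
In Cases I and II there are $A\ge2$, $\varepsilon_1>0$ and $C$ with the following property. Let $u\in\cF_\loc(\Omega;N)$ and $c\in\R^m$, and let $B$ be a ball of radius $r$ with $\overline{AB}\subset\Omega$ and $\Theta_u(AB)\le\varepsilon_1$. Then there are a compact set $K$ with $B\subset K\subset AB$ and a map $w\in\cF_\loc(\Omega;N)$, equal to $u$ a.e.\ off $K$, such that
\[
\frac{r^\beta}{\mu(B)}\G w(K)\le\frac12\Theta_u(AB)+C\Big(\fint_{AB}|u-c|\,d\mu\Big)^2 .
\]
\end{lemma}

The idea behind it comes from Eriksson-Bique's solution of the resistance conjecture \cite{EB}; see \cite{Mu} for a non-local version. There, two functions have to be joined across an annulus, and multiplying by a cutoff function is not available because its energy cannot yet be controlled. Instead one uses averages over balls whose radius is comparable to the distance to the set where the function must be kept. This is Whitney blending. In Case I we use the cutoff functions that it produces in \cite{EB}, followed by the Hardt--Lin projection.

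In Case II we blend directly. Multiplying by a cutoff would leave $N$, while an average stays near $N$ on every ball where $\Theta_u$ is small. The centres of the remaining balls form a set of small content in codimension two. This set may cross every annulus, but a generic translate of a two-dimensional set misses it. We therefore first compose $u$ with a Sobolev self-map of $G$ which is the identity outside a ball and has two-dimensional image inside. Then we translate this map at random and take Whitney averages along its image.

Several ingredients have Euclidean ancestors. Smoothing at a variable radius appears in \cite{SU,BPVS}, and generic translates of skeleta in \cite{Wh,BPVS}. Extension through a Whitney complex is used in \cite{LS}.

The counterexample uses a feature of $\bH^1$: a circle-valued map can wind around a horizontal line with finite energy. We place thin dipoles, in the spirit of \cite{BCL}, along a dense family of such lines. In $\bH^1\times\R$ they cannot be removed, because the product of a horizontal loop with an interval is a horizontal surface.

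\subsection{Outline}
Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:main} deduces the positive results from Lemma \ref{lem:blend} and constructs the counterexample. Lemma \ref{lem:blend} is proved in Section \ref{sec:blend}.

\subsection*{Basic Notation}
Balls are open, $\lambda B(x,r)=B(x,\lambda r)$, and $f_B=\fint_Bf\,d\mu$. We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $N$ and on the structural constants of $X$; subscripts indicate further dependence. Fix $\tau>0$ such that the nearest point projection $\Pi$ is smooth near the closed $\tau$-neighbourhood $N_\tau$ of $N$, and extend $\Pi$ to a smooth compactly supported map of $\R^m$.

\section{Dirichlet spaces and minimizing maps}\label{sec:prelim}

\subsection{Energy measures}
We refer to \cite{FOT} for Dirichlet forms, and always use quasicontinuous representatives. The space $\cF_\loc(\Omega)$ consists of the functions that agree with an element of $\cF$ on each relatively compact open subset of $\Omega$. The space $\cF_\loc(\Omega;N)$ consists of the maps $u\in\cF_\loc(\Omega)^m$ with $u\in N$ a.e., and $\G u=\sum_i\G{u^i}$. Energy measures do not charge sets of zero capacity, and $\G{\max(f,g)}\le\G f+\G g$. If $F$ is a $C^1$ map with bounded derivative, the chain rule gives
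\begin{equation}\label{eq:chain}
d\G{F\circ u}\le|DF(u)|^2\,d\G u,
\end{equation}
where $|DF|$ is the operator norm.

\begin{lemma}\label{lem:EL}
Let $u$ be minimizing in $\Omega$, and let $\varphi\in(\cF\cap L^\infty)^m$ vanish off a compact set $K\subset\Omega$. Then $|\cE(u,\varphi)|\lesssim\|\varphi\|_\infty\G u(K)$.
\end{lemma}

\begin{proof}
At points of $N$ the derivative $D\Pi$ is an orthogonal projection, so $|D\Pi(y)|^2\le1+Cd(y,N)$. For small $|t|$, comparison with $\Pi(u+t\varphi)$ and \eqref{eq:chain} give
\[
\G u(K)\le(1+C|t|\|\varphi\|_\infty)\big(\G u(K)+2t\cE(u,\varphi)+t^2\cE(\varphi)\big).
\]
Divide by $|t|$ and let $t\to0$ from either side.
\end{proof}

\subsection{Cutoff functions and harmonic functions}
From now on $X$ is admissible. We use the following result, after enlarging $\Lambda$ if necessary.

\begin{theorem}[{\cite[Theorems 1.1 and 1.4]{EB}}]\label{thm:EB}
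For every ball $B$ of radius $r$ there is $\psi_B\in\cF$ with $0\le\psi_B\le1$, $\psi_B=1$ on $B$ and $\psi_B=0$ off $2B$, such that
\begin{equation}\label{eq:CS}
\int f^2\,d\G{\psi_B}\lesssim\G f(\Lambda B)+r^{-\beta}\int_{2B}f^2d\mu\qquad(f\in\cF).
\end{equation}
Moreover, there is $\kappa\in(0,1)$ such that $\operatorname{ess\,sup}_{\kappa B}h\lesssim\operatorname{ess\,inf}_{\kappa B}h$ for all bounded $h\ge0$ harmonic in $B$.
\end{theorem}

The usual iteration of the Harnack inequality gives $\alpha>0$ such that, for these $h$,
\begin{equation}\label{eq:osc}
\operatorname*{ess\,osc}_{\theta B}h\lesssim\theta^\alpha\fint_{\kappa B}h\,d\mu\qquad(0<\theta\le\kappa).
\end{equation}
Let $\cF_0(B)$ be the closure of $\cF\cap C_c(B)$ in $\cF$.

\begin{lemma}\label{lem:PI}
Let $B=B(x,r)$. If $r<\diam(X)/4$ and $f\in\cF_0(B)$, then
\begin{equation}\label{eq:Fried}
\int_Bf^2d\mu\lesssim r^\beta\cE(f).
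\end{equation}
If $f\in\cF_\loc$ near $\overline{3B}$ and $0<s<1/\Lambda$, then
\begin{equation}\label{eq:interp}
\fint_{2B}f^2d\mu\le Cs^\beta\Theta_f(3B)+C_s\Big(\fint_{3B}|f|\,d\mu\Big)^2.
\end{equation}
\end{lemma}

\begin{proof}
By connectedness there is $y$ with $d(x,y)=2r$. In the first claim $f$ vanishes on $B(y,r)\subset3B$, so (PI) on $3B$ and (VD) give \eqref{eq:Fried}.

For the second claim, cover $2B$ by balls $B_i$ of radius $sr$ with $sr$-separated centres in $2B$. The balls $\Lambda B_i\subset3B$ have bounded overlap. Sum the inequalities $\int_{B_i}f^2d\mu\lesssim(sr)^\beta\G f(\Lambda B_i)+\mu(B_i)f_{B_i}^2$, and use $|f_{B_i}|\le C_s\fint_{3B}|f|\,d\mu$.
\end{proof}

Let $r<\diam(X)/4$, and let $f$ be bounded and in $\cF_\loc$ near $\overline B$. By \eqref{eq:Fried} there is a unique function $H_Bf$ which is harmonic in $B$ and has $f-H_Bf\in\cF_0(B)$. It depends linearly on $f$, obeys the maximum principle, and satisfies $\cE(f-H_Bf)\le\G f(\overline B)$.

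\subsection{Carnot groups}
A Carnot group $G$ carries its left-invariant Carnot--Carath\'eodory metric, dilations $\delta_t$, and a Haar measure invariant under both left and right translations. We have $|B(x,r)|=c_Gr^Q$. We write $\nabla f=(X_1f,\dots,X_lf)$ and $\cF=W^{1,2}(G)$. The energies in Theorem \ref{thm:B} are admissible with $\beta=2$: (PI) is Jerison's theorem \cite{Je}, and (Cap) holds with Lipschitz cutoffs.

A Borel function $g$ is an \emph{upper gradient} of a map $\Phi$ if $d(\Phi(p),\Phi(q))\le\int_\gamma g\,ds$ for every rectifiable curve $\gamma$ from $p$ to $q$. It is a \emph{weak} upper gradient if this holds outside a curve family of zero $2$-modulus. A bounded function with a weak upper gradient $g\in L^2$ lies locally in $W^{1,2}$, and $|\nabla f|\lesssim g$ a.e.; see \cite[Section 11]{HK} and \cite{HKST}. We allow $G=\R^m$.

\section{Proof of Main Theorems}\label{sec:main}

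\subsection{Partial regularity}
We first compare a minimizer with its harmonic replacement. The truncation argument is that of \cite{BG}.

\begin{lemma}\label{lem:compare}
Let $u$ be minimizing in $\Omega$. Let $B$ have radius less than $\diam(X)/4$ and $\overline{\Lambda B}\subset\Omega$, and put $\varepsilon^2=\Theta_u(\Lambda B)$. Then for $0<\theta\le\kappa$,
\[
\inf_{c\in\R^m}\fint_{\theta B}|u-c|\,d\mu\le C\theta^\alpha\varepsilon+C_\theta\,\varepsilon^{4/3}.
\]
\end{lemma}

\begin{proof}
Fix a component $f=u^i$ and let $g=f-H_Bf$. By \eqref{eq:Fried}, $\fint_Bg^2d\mu\lesssim\varepsilon^2$. For $\lambda>0$ let $g_\lambda=\max(-\lambda,\min(g,\lambda))\in\cF_0(B)$. Harmonicity of $H_Bf$ and Lemma \ref{lem:EL} give
\[
\cE(g_\lambda)\le\cE(g,g_\lambda)=\cE(f,g_\lambda)\lesssim\lambda\,\G u(\overline B).
\]
Hence $\fint_Bg_\lambda^2d\mu\lesssim\lambda\varepsilon^2$. Since $|g|\le|g_\lambda|+g^2/\lambda$, the choice $\lambda=\varepsilon^{2/3}$ yields
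\[
\fint_B|g|\,d\mu\lesssim\lambda^{1/2}\varepsilon+\varepsilon^2/\lambda\lesssim\varepsilon^{4/3}.
\]
(If $\varepsilon=0$, then $g=0$.)

Next write $H_Bf-f_B=h_+-h_-$ with $h_\pm=H_B\big((f-f_B)_\pm\big)\ge0$. By (PI) and \eqref{eq:Fried}, $\fint_Bh_\pm^2d\mu\lesssim\varepsilon^2$. So \eqref{eq:osc} bounds the oscillation of $H_Bf$ on $\theta B$ by $C\theta^\alpha\varepsilon$. Finally, $\fint_{\theta B}|g|\,d\mu\le C_\theta\fint_B|g|\,d\mu$ by (VD).
\end{proof}

\begin{theorem}\label{thm:eps}
In Cases I and II there are $\varepsilon_0,\alpha_0>0$ with the following property. If $u$ is minimizing in $\Omega$, $B$ has radius $r<\diam(X)/4$, $\overline B\subset\Omega$ and $\Theta_u(B)\le\varepsilon_0$, then
\begin{equation}\label{eq:morrey}
\Theta_u(B(y,s))\lesssim(s/r)^{2\alpha_0}\Theta_u(B)\qquad(y\in\tfrac12B,\ 0<s\le r/4),
\end{equation}
and $u$ has an $\alpha_0$-H\"older representative on $\frac14B$. Moreover, every minimizing map is partially regular.
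\end{theorem}

\begin{proof}
Let $B_j=A^{-j}B$ and $\Theta_j=\Theta_u(B_j)$, with $A$ from Lemma \ref{lem:blend}. Fix $j_0$ with $A^{-j_0}\le\kappa/\Lambda$, and let $J>j_0$. By (VD), $\Theta_j\le C_J\Theta_0$ for $j\le J$. So $\Theta_j\le\varepsilon_1$ for these $j$ once $\Theta_0$ is small in terms of $J$.

Apply Lemma \ref{lem:blend} to $B_{j+1}$ and use minimality. Then apply Lemma \ref{lem:compare} to $\Lambda^{-1}B$ with $\theta=\Lambda A^{-j}$. For $j_0\le j<J$ we obtain
\[
\Theta_{j+1}\le\tfrac12\Theta_j+CA^{-2\alpha j}\Theta_0+C_J\Theta_0^{4/3}.
\]
Therefore
\[
\Theta_J\le C\Big(2^{-J}+\sum_{j=j_0}^{J}2^{j-J}A^{-2\alpha j}\Big)\Theta_0+C_J\Theta_0^{4/3}.
\]
The bracket tends to zero as $J\to\infty$. Choosing first $J$ and then a threshold $\varepsilon_2>0$, we find that $\Theta_0\le\varepsilon_2$ implies $\Theta_J\le\frac12\Theta_0$.

For $y\in\frac12B$ we have $\Theta_u(B(y,r/4))\lesssim\Theta_u(B)$. If $\varepsilon_0$ is small, we can iterate the last implication on balls centred at $y$, and this gives \eqref{eq:morrey}. H\"older continuity follows from \eqref{eq:morrey} and (PI) by telescoping averages over dyadic balls.

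Let $\Sigma$ be the set of $x\in\Omega$ such that $\Theta_u(B(x,r))>\varepsilon_0$ for all sufficiently small $r$. By \eqref{eq:morrey}, $\Sigma$ is relatively closed, and $u$ is locally H\"older off $\Sigma$.

Let $K\subset\Sigma$ be compact, let $U\Subset\Omega$ be an open neighbourhood of $K$, and let $\rho>0$. The $5r$-covering lemma gives finitely many disjoint balls $B_i\subset U$, of radii $r_i<\rho$, such that the balls $5B_i$ cover $K$ and
\begin{equation}\label{eq:cover}
\sum_i\mu(5B_i)r_i^{-\beta}\lesssim\G u(U).
\end{equation}
Let $\varphi_\rho$ be the maximum of the functions given by (Cap) for the balls $5B_i$, truncated to $[0,1]$. It equals $1$ near $K$. By \eqref{eq:cover} its energy is bounded uniformly in $\rho$, and $\|\varphi_\rho\|_{L^2}^2\lesssim\rho^\beta\G u(U)$.

Thus $\varphi_\rho\to0$ weakly in $\cF$. By Mazur's lemma, convex combinations tend to zero in norm, so $K$ has zero capacity. Consequently $\G u(K)=0$. Letting $U$ decrease to $K$ in \eqref{eq:cover} gives $\mathcal H^{-\beta}(K)=0$. Since $\Sigma$ is $\sigma$-compact, the proof is complete.
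\end{proof}

This proves Theorem \ref{thm:B} and the implication (1)$\Rightarrow$(2) of Theorem \ref{thm:A}. The implication (2)$\Rightarrow$(3) is immediate, since a set of zero capacity has measure zero.

\subsection{A nowhere continuous minimizer}
It remains to prove (3)$\Rightarrow$(1). Write $\bH^1=\R^3$ with
\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+yx').
\]
The horizontal frame is $\partial_x+y\partial_z,\ \partial_y$, and $\delta_t(x,y,z)=(tx,ty,t^2z)$. On $\bH^1\times\R$ we add the field $\partial_s$, where $s$ is the last coordinate. Let $D$ be the unit ball of $\bH^1$, and let $D_1,D_2,\dots$ be a base of open subsets of $D$.

\begin{lemma}\label{lem:vortex}
There are a map $v\in W^{1,2}(2D;S^1)$, Lipschitz loops $\omega_j:S^1\to\bH^1$ and sets $E_j\subset\bH^1$ of positive measure with the following property. For each $a\in E_j$, the translated loop $a\omega_j$ lies in $D_j$, and $v\circ(a\omega_j)$ is continuous of degree $\pm1$.
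\end{lemma}

\begin{proof}
\textbf{One dipole.} Let $\zeta_\pm(y,z)=y|y|+i(z\mp1)$. The phase of $\zeta_+/\zeta_-$ is locally Lipschitz away from $(0,\pm1)$, has degree $\pm1$ around these points, and tends to $1$ at infinity. Cutting off its argument far from the origin, we get a map $V(y,z)$ into $S^1$ with the same singularities, equal to $1$ off some square $[-R,R]^2$.

Near $(0,\pm1)$ we have
\[
|\partial_yV|+|y\partial_zV|\lesssim|\zeta_\pm|^{-1/2},
\]
and the set $\{|\zeta_\pm|^{1/2}<t\}$ has area at most $Ct^3$. Hence $\int_{\R^2}\big(|\partial_yV|^2+y^2|\partial_zV|^2\big)<\infty$. Regard $V$ as a function on $\bH^1$ that does not depend on $x$. Almost every integral curve of each of the two horizontal fields avoids its two singular lines, so $V\in W^{1,2}_\loc(\bH^1;S^1)$.

For $p\in D$ and $0<t<1$ put $V_{p,t}(q)=V(\delta_{1/t}(p^{-1}q))$. This map equals $1$ off the closed tube
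\[
T_{p,t}=p\cdot\{|y|\le Rt,\ |z|\le Rt^2\}.
\]
By scaling, $\int_{2D}|\nabla V_{p,t}|^2\lesssim t$ and $|T_{p,t}\cap2D|\lesssim t^3$.

As $t\downarrow0$ the tubes decrease to the line $p\ell$, where $\ell$ is the $x$-axis. If $\omega$ is a Lipschitz loop, the set of $a$ for which $a\omega$ meets $p\ell$ is $\{q\,\omega(\theta)^{-1}:q\in p\ell,\ \theta\in S^1\}$. This is a locally Lipschitz image of a surface in $\R^3$, so it is null. Hence, for every bounded measurable $E$,
\begin{equation}\label{eq:miss}
|\{a\in E:\ a\omega\text{ meets }T_{p,t}\}|\longrightarrow0\qquad(t\to0).
\end{equation}

\textbf{Induction.} We choose $v_j=V_{p_j,t_j}$, $\omega_j$ and bounded open sets $E'_j$ in turn. Suppose this has been done for the indices less than $j$. Pick $p_j\in D_j$ off the finitely many singular lines created so far. Pick a ball $D_j'\subset D_j$ around $p_j$ on which $v_1\cdots v_{j-1}$ is continuous with oscillation less than $1$.

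Using \eqref{eq:miss}, choose $t_j\le2^{-j}$ such that $p_j(0,0,t_j^2)\in D_j'$ and
\[
|\{a\in E_i':\ a\omega_i\text{ meets }T_{p_j,t_j}\}|\le2^{-j}|E_i'|\qquad(i<j).
\]
The map $v_j$ has degree $\pm1$ on a small Euclidean circle in $D_j'$ around its singular line through $p_j(0,0,t_j^2)$. Join consecutive points of a fine partition of this circle by geodesics of $\bH^1$. This gives a uniformly close Lipschitz loop $\omega_j$, on which $v_j$ has the same degree.

Let $E_j'$ be a neighbourhood of the identity so small that, for $a\in E_j'$, the loop $a\omega_j$ lies in $D_j'$, avoids the singular lines of $v_j$, and gives the same degree. The product $v_1\cdots v_{j-1}$ has degree zero on every loop in $D_j'$. So $v_1\cdots v_j$ has degree $\pm1$ on $a\omega_j$.

\textbf{Conclusion.} Almost every point of $2D$ lies in finitely many tubes, and $\sum_jt_j^{1/2}<\infty$. So $v=\prod_jv_j$ belongs to $W^{1,2}(2D;S^1)$. Let $E_j$ be the set of $a\in E_j'$ for which $a\omega_j$ misses all tubes with index greater than $j$. Then $|E_j|\ge(1-2^{-j})|E_j'|>0$, and $v=v_1\cdots v_j$ on $a\omega_j$ for $a\in E_j$.
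\end{proof}

We also need a standard fact. Let $I$ be a bounded interval and $W\in W^{1,2}(S^1\times I;N)$. Then the loops $W(\cdot,s)$, for $s$ outside a null set, are continuous and mutually freely homotopic. Indeed, smooth $N$-valued maps are dense on two-dimensional domains \cite[Section 4]{SU2}. A subsequence of the approximations converges in $W^{1,2}(S^1)$, hence uniformly, on almost every circle, and uniformly close loops in $N$ are homotopic.

\begin{proof}[Proof of (3)$\Rightarrow$(1) in Theorem \ref{thm:A}]
Suppose $\gamma:S^1\to N$ is a smooth non-contractible loop. Put $u_0(q,s)=\gamma(v(q))$ on $\Omega'=2D\times(-1,2)$, and let $\Omega=D\times(0,1)$. Minimize $\int_{\Omega'}|\nabla u|^2$ among the maps in $W^{1,2}(\Omega';N)$ that equal $u_0$ a.e.\ off $\Omega$. A minimizer $u$ exists by weak lower semicontinuity and the local Rellich theorem, and it is minimizing in $\Omega$.

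Suppose that a representative of $u$ is continuous at some point of $\Omega$. Then there are $j$, an interval $I'\subset(0,1)$ and $y_0\in N$ with $|u-y_0|\le\tau$ a.e.\ on $D_j\times I'$. Let $I=(-\frac12,1)$ and
\[
W_a(\theta,s)=u(a\omega_j(\theta),s).
\]
The map $(\theta,s)\mapsto(a\omega_j(\theta),s)$ is Lipschitz into $\bH^1\times\R$. If $u$ is replaced by a smooth function, the chain rule and the right invariance of Haar measure give
\[
\int_{E_j}\|W_a\|^2_{W^{1,2}(S^1\times I)}\,da\le C_j\|u\|^2_{W^{1,2}(D\times I)}.
\]
Approximating $u$ by smooth functions, we see that $W_a\in W^{1,2}(S^1\times I;N)$ for a.e.\ $a\in E_j$.

By Fubini's theorem we can fix such an $a$ with two further properties. For a.e.\ $s<0$, the loop $W_a(\cdot,s)$ is $\gamma\circ v\circ(a\omega_j)$, which is not contractible. For a.e.\ $s\in I'$, the loop $W_a(\cdot,s)$ stays within distance $\tau$ of $y_0$, so it is contracted by the image under $\Pi$ of a straight-line homotopy. This contradicts the fact recalled above.
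\end{proof}

\section{Whitney Blending for Maps}\label{sec:blend}

We now prove Lemma \ref{lem:blend}. Both cases use the following extension result. It produces the Hardt--Lin projection in Case I and the self-map of $G$ in Case II.

\subsection{Extension through a two-dimensional complex}
For an open set $O$ in a Carnot group $G$, write $O_\eta=\{y\in O:d(y,G\setminus O)>\eta\}$.

\begin{proposition}\label{prop:ext}
Let $O\subset G$ be bounded and open, let $Y$ be Lipschitz $1$-connected, and let $f:G\setminus O\to Y$ be Lipschitz. Then $f$ has a Borel extension $\Phi:G\to Y$ such that:
\begin{enumerate}
\item[(i)] $d(\Phi(y),f(z))\le Cd(y,z)$ for $y\in O$ and $z\notin O$;
\item[(ii)] $\Phi$ has an upper gradient $g\ge1$ which is constant off $O$ and belongs to $L^2(O)$;
\item[(iii)] for each $\eta>0$, the set $\Phi(O_\eta)$ lies in a finite union of Lipschitz images of $[0,1]^2$.
\end{enumerate}
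\end{proposition}

\begin{proof}
Constants in this proof may depend on $G$, $Y$ and $f$. Take a Whitney cover of $O$ by balls $B_i=B(x_i,r_i)$, $i\in I$, with $r_i=d(x_i,G\setminus O)/10$. Each $3B_i$ meets boundedly many $3B_j$, all of comparable radius, and each compact subset of $O$ meets finitely many. Let $\hat x_i$ be a point of $G\setminus O$ nearest to $x_i$. Let $\psi_i:G\to[0,1]$ be $1/r_i$-Lipschitz, equal to $1$ on $B_i$ and to $0$ off $2B_i$.

\textbf{Random thresholds.} Let $b_i$ be independent and uniform in $[\frac13,\frac23]$. For $y\in O$, let $\sigma(y)$ be the minimum of $\frac14$ and the third smallest of the numbers $|\psi_i(y)-b_i|$, $i\in I$. Only the boundedly many $i$ with $y\in2B_i$ can give a number below $\frac14$.

Hence $\sigma$ is $C/r_i$-Lipschitz on $B_i$, and $\mathbb P(\sigma(y)<t)\le Ct^3$ for $t\le\frac14$. It follows that $\mathbb E\int_O\sigma^{-2}<\infty$. Fix thresholds for which $\sigma^{-1}\in L^2(O)$.

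Where $\sigma>0$, define
\[
\xi_i=\frac12+\frac{\max(-\sigma,\min(\sigma,\psi_i-b_i))}{2\sigma}\in[0,1].
\]
Then $\xi_i=0$ where $\psi_i=0$, and $\xi_i=1$ where $\psi_i=1$. At each point at most two of the $\xi_i$ lie in $(0,1)$. Near a point $y\in B_j$ with $\sigma(y)>0$, the map $\xi=(\xi_i)$ is Lipschitz into $\ell^1(I)$ with constant $C/(r_j\sigma(y))$.

\textbf{The complex.} Let $\mathcal K$ be the union of the faces
\[
F(S,J)=\{p\in[0,1]^I:\ p_i=1\text{ for }i\in S,\ \ p_i=0\text{ for }i\notin S\cup J\},
\]
where $S\ne\emptyset$, $S\cap J=\emptyset$, $|J|\le2$ and $\bigcap_{i\in S\cup J}2B_i\neq\emptyset$. This is a cubical complex of dimension at most two, and $\xi$ takes values in it.

Define $\phi:\mathcal K\to Y$ on the vertex $F(S,\emptyset)$ to be $f(\hat x_i)$ for some $i\in S$. Extend $\phi$ over the edges and then over the squares by Lipschitz $1$-connectedness. Then $\phi$ is $Cr_i$-Lipschitz on $F(S,J)$ for each $i\in S$.

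Suppose $p,q\in\mathcal K$ differ by less than $1$ in every coordinate. Let $p'_i=q_i$ if $q_i\in\{0,1\}$, and $p_i'=p_i$ otherwise. Then $p'$ lies in the smallest face containing $p$ and in the smallest face containing $q$, and $\|p-p'\|_1+\|p'-q\|_1=\|p-q\|_1$. So the Lipschitz bound for $\phi$ also holds between such points.

\textbf{The extension.} Put $\Phi=\phi\circ\xi$ on $\{\sigma>0\}$ and $\Phi=f$ off $O$. If $\sigma(y)=0$, put $\Phi(y)=f(\hat x_i)$ for the first $i$ with $y\in B_i$. For $y\in B_i$ we have $d(\Phi(y),f(\hat x_i))\le Cr_i$ and $d(y,\hat x_i)\le11r_i\le Cd(y,G\setminus O)$. This gives (i). Since $O_\eta$ meets finitely many $2B_i$, we also get (iii).

Let $g=C/\sigma$ on $O$ and $g=C$ off $O$, with $C$ large. For a curve that meets $G\setminus O$, the upper gradient inequality follows from (i) and the Lipschitz property of $f$. A non-constant curve in $O$ on which $g$ is integrable avoids $\{\sigma=0\}$, because $\sigma$ is locally Lipschitz. Along such a curve the local Lipschitz constant of $\Phi$ is at most $C/\sigma$. This proves (ii).
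\end{proof}

\subsection{Simply connected targets}

\begin{proof}[Proof of Lemma \ref{lem:blend} in Case I]
We take $A=3$ and need no smallness. Let $B=B(x,r)$. The construction is local, so we may regard $u$ as a bounded element of $\cF^m$ which takes values in $N$ near $\overline{3B}$.

\textbf{Joining $u$ to a constant in $\R^m$.} Let $k\in\mathbb N$ and $t=r/(k(2\Lambda+2))$. Divide $2B\setminus B$ into $k$ annuli of equal width. One of them,
\[
R=B(x,s+\Lambda t)\setminus B(x,s-(\Lambda+2)t),
\]
satisfies $\G u(R)\le\G u(2B)/k$.

Cover $B(x,s)$ by balls $B_i$ of radius $t$ with $t$-separated centres in $B(x,s)$. Let $\varphi=\max_i\psi_{B_i}$, with $\psi_{B_i}$ from Theorem \ref{thm:EB}. Then $\varphi=1$ on $B(x,s)$, and $\varphi=0$ off $K=\overline{B(x,s+2t)}$.

The measure $\G\varphi$ vanishes on $B(x,s)$. It is therefore at most the sum of $\G{\psi_{B_i}}$ over those $i$ whose centres are at distance at least $s-2t$ from $x$. For these $i$, the balls $\Lambda B_i$ lie in $R$ and have bounded overlap. Let $v=u-\varphi(u-c)$. The product rule and \eqref{eq:CS} give
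\begin{equation}\label{eq:v}
\G v(K)\lesssim\G u(R)+t^{-\beta}\int_{2B}|u-c|^2d\mu .
\end{equation}

\textbf{Projecting to $N$.} We follow \cite{HL}. A compact simply connected Riemannian manifold is Lipschitz $1$-connected \cite[Theorem 5.1]{LS}. Apply Proposition \ref{prop:ext} in $\R^m$, with $O$ a large ball minus $N_\tau$, $f=\Pi$ on $N_\tau$, and $f$ constant outside the ball. This gives $P:\R^m\to N$ which equals $\Pi$ on $N_\tau$, is constant outside a ball, and has $DP\in L^2(\R^m)$.

Let $F$ be smooth with bounded derivative, and let $U\subset X$ be Borel. By \eqref{eq:chain}, the mean value theorem and Fubini's theorem,
\begin{align}
\int_{\R^m}\G{F(v+a)}(U)\,da&\le\|DF\|_{L^2}^2\,\G v(U),\label{eq:avg}\\
\int_{\R^m}\|F(v+a)-F(a)\|_{L^2(\mu)}^2\,da&\le\|DF\|_{L^2}^2\,\|v\|^2_{L^2(\mu)}.\nonumber
\end{align}
Apply these inequalities to differences of mollifications of $P$. They show that $P(v+a)-P(a)\in\cF^m$ for a.e.\ $a$, and that \eqref{eq:avg} holds for $F=P$.

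Choose $\rho\in(0,\tau)$, depending only on $N$, such that the maps $\Pi_a=\Pi(\cdot+a)|_N$ with $|a|<\rho$ are diffeomorphisms of $N$ with uniformly Lipschitz inverses. By \eqref{eq:avg}, for some such $a$ the map
\[
w=\Pi_a^{-1}\big(P(v+a)\big)
\]
satisfies $\G w(K)\lesssim\G v(K)$. It takes values in $N$ and equals $v$ wherever $v\in N$. In particular it equals $u$ on a neighbourhood of $\overline{3B}$ with $K$ removed, and we continue it by $u$ to the rest of $\Omega$.

By \eqref{eq:v} and (VD),
\[
\frac{r^\beta}{\mu(B)}\G w(K)\lesssim\frac1k\Theta_u(3B)+k^\beta\fint_{2B}|u-c|^2d\mu.
\]
Choose $k$ large, and then apply \eqref{eq:interp} to the components of $u-c$ with a sufficiently small parameter.
\end{proof}

\subsection{Blending in Carnot groups}

\begin{proof}[Proof of Lemma \ref{lem:blend} in Case II]
\textbf{Preparations.} After a left translation and a dilation, $B=B_1$, where $B_s$ denotes the ball of radius $s$ about the identity. Apply Proposition \ref{prop:ext} with $O=B_2$, $Y=G$ and $f$ the identity. The resulting $\Phi$ and $g$ depend only on $G$. Fix $L$ with $\Phi(B_3)\subset B_L$, and let
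\[
A=L+2\Lambda+2,\qquad e=\int_{B_A}|\nabla u|^2 .
\]
Energy measures are comparable to $|\nabla\cdot|^2dx$. So it suffices, for each $\delta>0$ and all $u$ with $e$ small in terms of $\delta$, to find $K$ and $w$ with
\begin{equation}\label{eq:goal}
\int_K|\nabla w|^2\le\delta e+C_\delta\Big(\fint_{B_A}|u-c|\Big)^2.
\end{equation}

\textbf{Averages.} For $t>0$ let $Mf(z,t)$ be the average of $f$ against the probability density proportional to $(1-d(z,\cdot)/t)_+$. Let $Mf(z,0)=f(z)$. The density is at most $Ct^{-Q}$, and its local Lipschitz constant in $(z,t)$ is at most $Ct^{-Q-1}$. Hence, for $t>0$ and every constant $c'$, the function $Mf$ is Lipschitz near $(z,t)$ with constant at most
\begin{equation}\label{eq:lip}
\frac Ct\fint_{B(z,2t)}|f-c'|.
\end{equation}
By (PI), the local Lipschitz constant is therefore at most $CH_f(z,t)$, where
\[
H_f(z,t)^2=\fint_{B_{2\Lambda}}|\nabla f|^2(z\,\delta_th)\,dh .
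\]
If $f$ is smooth, then $Mf$ and $H_f$ are continuous up to $t=0$. Shifting curves in the $t$-direction and passing to the limit, we see that $CH_f$ is an upper gradient of $Mf$ on $G\times[0,\infty)$.

\textbf{Definition of the blend.} Let $\eta\in(0,1)$ and
\[
t(y)=\min\big\{\eta,\ (d(y,G\setminus O)-\eta)_+\big\}.
\]
This function is $1$-Lipschitz, vanishes off $O_\eta$, and equals $\eta$ on $O_{2\eta}$. For $a\in B_1$ and $y\in B_3$ set
\[
T_af(y)=Mf\big(a\Phi(y),\,t(y)\big).
\]
Thus $T_af(y)=f(ay)$ for $y\notin O$.

\textbf{Energy near the boundary.} Let $f$ be smooth. Left translations are isometries, so $CH_f(a\Phi,t)\,g$ is a weak upper gradient of $T_af$. By right invariance of Haar measure, for each $y\in B_3$,
\[
\int_{B_1}H_f(a\Phi(y),t(y))^2da\le\int_{B_{A-1}}|\nabla f|^2,\qquad
\int_{B_1}|T_af(y)|^2da\lesssim\int_{B_{A-1}}|f|^2 .
\]
Hence, for every Borel set $E\subset B_3$,
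\begin{equation}\label{eq:layer}
\int_{B_1}\int_E|\nabla T_af|^2\,dy\,da\lesssim\int_Eg^2\ \int_{B_{A-1}}|\nabla f|^2 .
\end{equation}
The map $f\mapsto T_af$ is linear, and $u$ is a limit of smooth functions in $W^{1,2}(B_{A-1})$. It follows that $T_au\in W^{1,2}(B_3)^m$ for a.e.\ $a$, and that \eqref{eq:layer} holds for $f=u$. By Chebyshev's inequality, for all $a\in B_1$ outside a set of measure $|B_1|/4$,
\begin{equation}\label{eq:outer}
\int_{O\setminus O_{2\eta}}|\nabla T_au|^2\lesssim e\int_{O\setminus O_{2\eta}}g^2 .
\end{equation}

\textbf{Energy in the interior.} On the open set $O_{2\eta}$ we have $T_au=Mu(a\Phi,\eta)$. So \eqref{eq:lip} with $c'=c$ gives
\begin{equation}\label{eq:inner}
\int_{O_{2\eta}}|\nabla T_au|^2\le C_\eta\Big(\fint_{B_A}|u-c|\Big)^2\int_Og^2 .
\end{equation}

\textbf{The blend stays near $N$.} For $z\in B_{L+1}$ and $0<t\le1$, the fact that $u\in N$ a.e.\ and (PI) give
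\[
d(Mu(z,t),N)\le\fint_{B(z,t)}|Mu(z,t)-u|\lesssim\Big(t^{2-Q}\int_{B(z,\Lambda t)}|\nabla u|^2\Big)^{1/2}.
\]
Let $Z$ be the set of $z\in B_{L+1}$ such that $Mu(z,t)\notin N_\tau$ for some $t\in(0,1]$. For such a pair we have $t^{Q-2}\lesssim\int_{B(z,\Lambda t)}|\nabla u|^2$. By the $5r$-covering lemma there are points $z_i$ and radii $t_i\le 1$ with
\[
Z\subset\bigcup_iB(z_i,5\Lambda t_i),\qquad\sum_it_i^{Q-2}\lesssim e .
\]

By Proposition \ref{prop:ext}(iii), for each $i$ the set $\Phi(O_\eta)$ is covered by at most $C_\eta t_i^{-2}$ balls $B(y_l,t_i)$. If $a\Phi(O_\eta)$ meets $B(z_i,5\Lambda t_i)$, then $ay_l\in B(z_i,6\Lambda t_i)$ for some $l$. By right invariance, each such condition restricts $a$ to a set of measure $Ct_i^Q$. Therefore the set of $a\in B_1$ for which $a\Phi(O_\eta)$ meets $Z$ has outer measure at most
\[
C_\eta\sum_it_i^{Q-2}\le C_\eta e .
\]
This is at most $|B_1|/4$ if $e$ is small in terms of $\eta$.

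For every other $a$ we have $T_au(y)\in N_\tau$ whenever $t(y)>0$. Where $t(y)=0$, we have $T_au(y)=u(a\Phi(y))$, and this lies in $N$ for a.e.\ pair $(a,y)$ by Fubini's theorem.

\textbf{Conclusion.} We can thus choose $a\in B_1$ such that $T_au\in W^{1,2}(B_3)^m$, the bound \eqref{eq:outer} holds, $T_au\in N_\tau$ a.e., and $T_au(y)=u(ay)$ off $O$. Let $K=\overline{aB_2}$, so that $B_1\subset K\subset B_A$. Define
\[
w(x)=\Pi\big(T_au(a^{-1}x)\big)\quad\text{for }x\in aB_3,\qquad w=u\quad\text{elsewhere}.
\]
Then $w\in\cF_\loc(\Omega;N)$ and $w=u$ a.e.\ off $K$. Spheres in $G$ are null sets, so \eqref{eq:outer} and \eqref{eq:inner} give
\[
\int_K|\nabla w|^2\le Ce\int_{O\setminus O_{2\eta}}g^2+C_\eta\Big(\fint_{B_A}|u-c|\Big)^2 .
\]
Since $g\in L^2(O)$, the integral over $O\setminus O_{2\eta}$ tends to zero with $\eta$. Choosing $\eta$ in terms of $\delta$, and then the bound on $e$ in terms of $\eta$, we obtain \eqref{eq:goal}.
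\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} D. Allcock, An isoperimetric inequality for the Heisenberg groups, \emph{Geom. Funct. Anal.} 8 (1998).
\bibitem{BF} Z. Balogh and K. F\"assler, Rectifiability and Lipschitz extensions into the Heisenberg group, \emph{Math. Z.} 263 (2009).
\bibitem{BB} M. Barlow and R. Bass, Brownian motion and harmonic analysis on Sierpinski carpets, \emph{Canad. J. Math.} 51 (1999).
\bibitem{BG} L. Boccardo and T. Gallou\"et, Non-linear elliptic and parabolic equations involving measure data, \emph{J. Funct. Anal.} 87 (1989).
\bibitem{BPVS} P. Bousquet, A. Ponce and J. Van Schaftingen, Strong density for higher order Sobolev spaces into compact manifolds, \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem{BCL} H. Brezis, J.-M. Coron and E. Lieb, Harmonic maps with defects, \emph{Comm. Math. Phys.} 107 (1986).
\bibitem{EB} S. Eriksson-Bique, On the resistance conjecture, arXiv:2602.05477.
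\bibitem{FOT} M. Fukushima, Y. Oshima and M. Takeda, \emph{Dirichlet Forms and Symmetric Markov Processes}, 2nd ed., de Gruyter, 2011.
\bibitem{GJZ} H. Ge, W. Jiang and H.-C. Zhang, Partial regularity of harmonic maps from Alexandrov spaces, \emph{Int. Math. Res. Not.} (2022).
\bibitem{HK} P. Haj{\l}asz and P. Koskela, Sobolev met Poincar\'e, \emph{Mem. Amer. Math. Soc.} 145 (2000).
\bibitem{HS} P. Haj{\l}asz and P. Strzelecki, Subelliptic $p$-harmonic maps into spheres and the ghost of Hardy spaces, \emph{Math. Ann.} 312 (1998).
\bibitem{HKL} R. Hardt, D. Kinderlehrer and F.-H. Lin, Stable defects of minimizers of constrained variational principles, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 5 (1988).
\bibitem{HL} R. Hardt and F.-H. Lin, Mappings minimizing the $L^p$ norm of the gradient, \emph{Comm. Pure Appl. Math.} 40 (1987).
\bibitem{HKST} J. Heinonen, P. Koskela, N. Shanmugalingam and J. Tyson, \emph{Sobolev Spaces on Metric Measure Spaces}, Cambridge Univ. Press, 2015.
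\bibitem{Je} D. Jerison, The Poincar\'e inequality for vector fields satisfying H\"ormander's condition, \emph{Duke Math. J.} 53 (1986).
\bibitem{Jo} J. Jost, Generalized Dirichlet forms and harmonic maps, \emph{Calc. Var. Partial Differential Equations} 5 (1997).
\bibitem{JX} J. Jost and C.-J. Xu, Subelliptic harmonic maps, \emph{Trans. Amer. Math. Soc.} 350 (1998).
\bibitem{LS} U. Lang and T. Schlichenmaier, Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions, \emph{Int. Math. Res. Not.} (2005).
\bibitem{Lin} F.-H. Lin, Analysis on singular spaces, in \emph{Collection of Papers on Geometry, Analysis and Mathematical Physics}, World Scientific, 1997.
\bibitem{Lu} S. Luckhaus, Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold, \emph{Indiana Univ. Math. J.} 37 (1988).
\bibitem{Mu} M. Murugan, A simplified characterization of stable-like heat kernel estimates, arXiv:2602.06388.
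\bibitem{Ri} T. Rivi\`ere, Everywhere discontinuous harmonic maps into spheres, \emph{Acta Math.} 175 (1995).
\bibitem{SU} R. Schoen and K. Uhlenbeck, A regularity theory for harmonic maps, \emph{J. Differential Geom.} 17 (1982).
\bibitem{SU2} R. Schoen and K. Uhlenbeck, Boundary regularity and the Dirichlet problem for harmonic maps, \emph{J. Differential Geom.} 18 (1983).
\bibitem{Sh} Y. Shi, A partial regularity result of harmonic maps from manifolds with bounded measurable Riemannian metrics, \emph{Comm. Anal. Geom.} 4 (1996).
\bibitem{Wa} C. Wang, Subelliptic harmonic maps from Carnot groups, \emph{Calc. Var. Partial Differential Equations} 18 (2003).
\bibitem{WY} S. Wenger and R. Young, Lipschitz extensions into jet space Carnot groups, \emph{Math. Res. Lett.} 17 (2010).
\bibitem{Wh} B. White, Homotopy classes in Sobolev spaces and the existence of energy minimizing maps, \emph{Acta Math.} 160 (1988).
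\bibitem{XZ} C.-J. Xu and C. Zuily, Higher interior regularity for quasilinear subelliptic systems, \emph{Calc. Var. Partial Differential Equations} 5 (1997).
\bibitem{ZZ} H.-C. Zhang and X.-P. Zhu, Lipschitz continuity of harmonic maps between Alexandrov spaces, \emph{Invent. Math.} 211 (2018).
\end{thebibliography}

\end{document}
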